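# Nonsmooth Convex Optimization in Linear Memory with $\widetilde O(\sqrt d/\epsilon)$ Oracle Calls

Claude

*Autonomous unpublished manuscript*

**Abstract.** To minimize a Lipschitz convex function on the unit ball of $\mathbb R^d$ to accuracy $\epsilon$, cutting plane methods make $O(d\ln(1/\epsilon))$ first-order queries, but their memory is quadratic in $d$. Gradient descent stores only $O(d\ln(1/\epsilon))$ bits, but makes $1/\epsilon^2$ queries. Woodworth and Srebro asked which trade-offs between these two methods are possible. In particular, it has remained open whether gradient descent is Pareto-optimal at polynomial accuracy, as it is for the feasibility problem. We show that it is not. For every $\epsilon\le d^{-1/2}$, we give a randomized algorithm that stores $O(d\ln(1/\epsilon))$ bits and makes $\widetilde O(\sqrt d/\epsilon)$ queries, with $O(d)$ arithmetic operations per query. Building on Mhammedi's Gauge projections, we merge the objective and the constraint into one convex potential that can be evaluated by bisection. We then let a particle bounce on the graph of this potential with a random rebound speed. On a general convex set with a known interior ball and condition number $\kappa$, the method needs $\widetilde O(\kappa\sqrt d/\epsilon)$ first-order and separation queries, or $\widetilde O(\kappa d^{3/2}/\epsilon)$ value and membership queries.

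## 1 Introduction

This paper concerns the number of oracle calls needed to minimize a convex function when memory is scarce. Let $f$ be convex and 1-Lipschitz on the unit ball of $\mathbb R^d$, and suppose that each call returns a value and a subgradient. Cutting plane methods find an $\epsilon$-suboptimal point after $O(d\ln(1/\epsilon))$ calls, but they maintain a polytope or an ellipsoid, which takes at least of order $d^2$ bits. Gradient descent needs $O(d\ln(1/\epsilon))$ bits, which is the least possible [WS19], and $O(1/\epsilon^2)$ calls. For $\epsilon\gtrsim d^{-1/2}$ this number of calls is optimal even with unlimited memory [NY83, GKNS21]. For smaller $\epsilon$, neither method dominates the other, and Woodworth and Srebro [WS19] posed the problem of determining what can be achieved between them.

Most of the progress since then consists of lower bounds. In particular, Blanchard [Bla24] proved that gradient descent is essentially Pareto-optimal for the *feasibility problem*, in which a Separation Oracle is used to find a point of a convex set that contains a ball of radius $\epsilon$. For $\epsilon\ge e^{-d^{o(1)}}$, nearly linear memory forces nearly $1/\epsilon^2$ calls. The corresponding question for optimization was left open. To our knowledge, no algorithm with nearly linear memory was known to make $\mathrm{poly}(d)/\epsilon^{2-c}$ calls for any constant $c>0$.

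We answer this question with an algorithm that makes $\widetilde O(\sqrt d/\epsilon)$ calls. Our starting point is the reduction of Mhammedi [Mha22], designed for projection-free online learning. It locates the boundary of the feasible set by bisection, and adds a nonnegative multiple of a subgradient of the Gauge function to the gradient of the loss. Two of its features matter here. It needs only $O(d)$ numbers. It also turns the answers of a Separation Oracle into the gradient of a fixed convex potential whose *values* can be computed. With a potential, a momentum method has an energy, and we can control this energy without smoothness.

| Domain | Oracles | Objective | Previous best | This paper |
|---|---|---|---|---|
| Ball | First-order | Lipschitz | $1/\epsilon^2$ [NY83] | $\sqrt d/\epsilon$ (Cor. 10) |
| Ball | First-order | Lipschitz, $\mu$-strongly convex | $1/(\mu\epsilon)$ [NY83] | $\sqrt{d/(\mu\epsilon)}$ (Thm. 9) |
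| Ball | Value | Lipschitz | $d/\epsilon^2$ [Sha17] | $d^{3/2}/\epsilon$ (Thm. 8) |
| General | First-order, separation | Lipschitz | $\kappa^2/\epsilon^2$ [Mha22] | $\kappa\sqrt d/\epsilon$ (Thm. 8) |
| General | First-order, membership | Lipschitz | $d\kappa^2/\epsilon^2$ [Mha22] | $\kappa d^{3/2}/\epsilon$ (Thm. 8) |

*Table 1: Oracle calls with $\widetilde O(d)$ bits of memory at polynomially small accuracy, up to logarithmic factors. The fourth column lists the best bounds we know of. In the last row, our method needs only the values of the objective.*

**Contributions.** Our main result is Theorem 8. On the unit ball, it improves on gradient descent by a polynomial factor whenever $\epsilon\le d^{-1/2-c}$, using the same memory up to a constant. Thus, up to logarithmic factors, gradient descent is Pareto-optimal exactly in the range $\epsilon\gtrsim d^{-1/2}$, where it is optimal regardless of memory. Together with [Bla24], the result also shows that optimization is polynomially easier than feasibility under a memory constraint. Table 1 lists further consequences.

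The algorithm simulates a particle that falls under gravity and bounces on the graph of the potential. Convexity forces the particle to reach a better point before the total impulse of its bounces becomes large. Each bounce costs oracle calls, and elastic bounces can have arbitrarily small impulse. We therefore draw the rebound speed afresh at every bounce, with a typical value of about $d^{-1/2}$ in suitable units. Each such bounce can add energy of order $1/d$, and there are many more than $d$ bounces. The main step of the proof shows that these gains do not accumulate. The bounce preserves a Gibbs measure on a space of dimension $2d+1$, so a volume comparison bounds the total gain.

**Related Works.** Marsden, Sharan, Sidford and Valiant [MSSV22] first proved that nearly optimal query complexity requires superlinear memory. Stronger lower bounds appear in [BZJ23a, CP23, MNS26]. These bounds are polynomial in $d$ and do not determine the dependence on $\epsilon$. The closest upper bound is due to Blanchard, Zhang and Jaillet [BZJ23b]. For any $p\le d$, their recursive cutting plane method uses $O(\frac{d^2}{p}\ln\frac1\epsilon)$ bits and $(O(\frac dp\ln\frac1\epsilon))^p$ calls. With linear memory, this beats gradient descent only for $\epsilon\le d^{-\Omega(d)}$. Randomized smoothing [DBW12] reduces the number of iterations to $d^{1/4}/\epsilon$, but still uses $1/\epsilon^2$ calls in total.

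Several of our ingredients come from earlier work. The potential is a version of the surrogate of [Mha22] in the perspective form introduced by Fokkema, van der Hoeven, Lattimore and Mayo [FHLM24]. Radial reformulations were used earlier by Renegar [Ren16]. The stability of the gradient of a convex function at a random point is an idea of Lee, Sidford and Vempala [LSV18].

Resampling the normal velocity is the thermal wall of kinetic theory, and it also appears in forward event-chain Monte Carlo [MDS20]. The invariant measure of the billiard map and the virial identity are classical. A temperature of order $\epsilon/d$ is familiar from simulated annealing [KV06]. Hamiltonian flows give accelerated rates for smooth objectives [FW25, W+26]. Billiards have been proposed for sampling [GP14], and Eberle and Lörler [EL24] proved accelerated relaxation for the ideal continuous-time process. Our contribution is to combine these mechanisms into a query bound for nonsmooth optimization, from an arbitrary starting point and in finite precision. We use no mixing result.

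**Outline.** Section 2 defines the model, and Section 3 constructs the potential. Section 4 presents the algorithm, analyzes it with exact oracles, and derives the main theorems. Section 5 describes the implementation with approximate oracles and finitely many bits. Section 6 applies the result to standard problems, and Section 7 discusses its limits. The remaining proofs are in the appendices.

## 2 Setting and Definitions

We minimize a fixed convex function $f$ over a set $\mathcal C\subset\mathbb R^d$. We write $\|\cdot\|$ for the Euclidean norm and $\mathcal B(r)$ for the ball of radius $r$ centered at the origin.

**Assumption 1.** The set $\mathcal C$ is closed and convex, and $\mathcal B(1/\kappa)\subseteq\mathcal C\subseteq\mathcal B(1)$ for a known $\kappa\ge1$. The function $f\colon\mathcal C\to\mathbb R$ is convex and 1-Lipschitz, and $|f(0)|\le1$.

Other radii and Lipschitz constants are handled by rescaling. The bound on $f(0)$ serves only to keep function values short. We put $f_*=\min_{\mathcal C}f$.

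**Definition 1 (Oracles).** At $y\in\mathcal C$, a *Value Oracle* returns $f(y)$. A *First-Order Oracle* also returns a vector $g_y$ with $\|g_y\|\le1$ and $f(x)\ge f(y)+\langle g_y,x-y\rangle$ for all $x\in\mathcal C$. (Such a vector always exists.) At $w\in\mathbb R^d$, a *Membership Oracle* reports whether $w\in\mathcal C$. If $w\notin\mathcal C$, a *Separation Oracle* also returns some $a\ne0$ with $\langle a,x\rangle\le\langle a,w\rangle$ for all $x\in\mathcal C$.

**Definition 2 (Memory [WS19]).** An algorithm *uses $M$ bits* if it keeps only an $M$-bit state between oracle calls. Each query, and the final output, is a function of the state. The next state is a function of the current state, the oracle's answer and fresh randomness.

**Definition 3 (Gauge Function, Distance and Projection [Mha22]).** For $w\in\mathbb R^d$, let
$$\gamma_{\mathcal C}(w)=\inf\{\lambda>0:w\in\lambda\mathcal C\},\qquad S_{\mathcal C}(w)=\max\{0,\gamma_{\mathcal C}(w)-1\},\qquad \Pi_{\mathcal C}(w)=\frac{w}{1+S_{\mathcal C}(w)}.$$

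Under Assumption 1, the functions $\gamma_{\mathcal C}$ and $S_{\mathcal C}$ are convex and $\kappa$-Lipschitz, and $\Pi_{\mathcal C}(w)\in\mathcal C$.

**Additional Notation.** We write $e_1,\dots,e_d$ for the standard basis and $m=2d+1$. For an event $\mathcal E$, we write $\mathbb E[X;\mathcal E]=\mathbb E[X\,\mathbb I_{\mathcal E}]$. The notation $\widetilde O$ hides powers of $\ln(d\kappa/(\epsilon\delta))$, where $\delta$ is the failure probability.

## 3 Preliminaries: A Potential Built from the Gauge Function

The surrogate losses of [Mha22] have the form $\langle g,\cdot\rangle+bS_{\mathcal C}(\cdot)$ with $b\ge0$, and they change from round to round. We need a single function. Following [FHLM24], we use
$$\tilde f(w)=(1+S_{\mathcal C}(w))\,f(\Pi_{\mathcal C}(w))+3S_{\mathcal C}(w),\qquad w\in\mathbb R^d.$$
This is an upper envelope of such losses, as the next proof shows.

**Lemma 1.** *The function $\tilde f$ is convex and $5\kappa$-Lipschitz. It equals $f$ on $\mathcal C$, and $\tilde f(w)\ge f(\Pi_{\mathcal C}(w))$ for all $w$. In particular, every minimizer of $f$ on $\mathcal C$ minimizes $\tilde f$ on $\mathbb R^d$.*

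**Proof.** For $y\in\mathcal C$ and $g_y$ as in Definition 1, let $c_y=f(y)-\langle g_y,y\rangle$. Since $f(0)-2\le c_y\le f(0)$, we have $3+c_y\in[0,4]$. Therefore
$$A_y(w)=\langle g_y,w\rangle+c_y+(3+c_y)S_{\mathcal C}(w)\tag{1}$$
is convex and $(1+4\kappa)$-Lipschitz. With $x=\Pi_{\mathcal C}(w)$,
$$\tilde f(w)-A_y(w)=(1+S_{\mathcal C}(w))\big(f(x)-\langle g_y,x\rangle-c_y\big)\ge0,$$
and equality holds for $y=x$. Thus $\tilde f=\max_yA_y$, which proves the first claim. The others follow from $\tilde f(w)-f(x)=(f(x)+3)S_{\mathcal C}(w)$ and $|f|\le2$. ∎

The potential can be evaluated accurately by bisection. The next lemma is proved in Section 5.1.

**Lemma 2.** *Let $w\in\mathbb R^d$ and $\zeta\in(0,1)$. With $O(\ln(2+\kappa\|w\|/\zeta))$ membership calls and one value call, one can compute $y\in\mathcal C$ and $\hat f\in\mathbb R$ such that*
$$f(y)\le\hat f\qquad\text{and}\qquad|\hat f-\tilde f(w)|\le6\zeta.$$
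*With one further first-order call and at most one separation call, one can also compute $\tilde g$ such that*
$$\tilde f(w')\ge\tilde f(w)+\langle\tilde g,w'-w\rangle-10\zeta\qquad\text{for all }w'\in\mathbb R^d.$$

## 4 Efficient Convex Optimization in Linear Memory

The algorithm runs in epochs, each of which reduces the optimality gap by a constant factor. After translating and rescaling $\tilde f$, an epoch faces a function of the following kind.

**Assumption 2.** The function $F\colon\mathbb R^d\to\mathbb R$ is convex and 1-Lipschitz, and $|F(0)|\le1$. It has a minimizer $x_*$ with $\|x_*\|\le D$ for a known $D\ge1$. Its minimum $F_*$ satisfies $F(0)-F_*\le1$.

### 4.1 Algorithm for a Single Epoch

We first describe an epoch with exact access to $F$ and exact arithmetic.

**Arcs.** An *arc* is a triple $z=(p,v,h)\in\mathbb R^d\times\mathbb R^d\times\mathbb R=\mathbb R^m$. It represents the parabola $t\mapsto(p+tv,\ h-t^2/2)$, which has apex $(p,h)$ and horizontal velocity $v$. Its vertical velocity at time $t$ is $-t$. Define
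$$\phi_z(t)=F(p+tv)+t^2/2-h,\qquad H(z)=h+\|v\|^2/2 .$$
We call $H(z)$ the *energy* of the arc.

The function $\phi_z$ is strongly convex, and it is negative exactly when the parabola lies above the graph of $F$. We call $z$ *admissible* if $\min\phi_z<0$. In that case $\phi_z$ has two roots. The larger root $\bar t$ is the *landing time*, and $p+\bar tv$ is the *landing point*.

For $x\in\mathbb R^d$ and $u=(v,t)\in\mathbb R^{d+1}$, the arc with horizontal velocity $v$ that passes through $(x,F(x))$ at time $t$ is
$$\Psi(x,u)=\big(x-tv,\ v,\ F(x)+t^2/2\big),\qquad\text{and}\qquad H(\Psi(x,u))=F(x)+\|u\|^2/2.\tag{2}$$

**Parameters.** Given $\delta\in(0,1)$, let $P=\lceil C_0dD/\delta\rceil^2$ for a large absolute constant $C_0$, and set
$$\ell=\ln P,\qquad\tau=\frac1{400d\ell},\qquad N=\big\lceil120D\sqrt{d\ell}+50\ell\big\rceil,\qquad\rho=P^{-3}.$$
When $C_0$ is large enough,
$$\max\{d,\ D,\ 1/\delta,\ 1/\tau,\ N\}\le P/100.\tag{3}$$
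Let $Q=[0,\rho]^{2d}\times[4d\rho,(4d+1)\rho]$, a cube of side $\rho$ in $\mathbb R^m$.

---

**Algorithm 1** Bouncing on the Graph of $F$ (Exact Version).

Set $x_0=0$, $u_0=(v_0,t_0)=0$ and $Y_0=\Psi(x_0,u_0)$. For $k=1,\dots,N$:

1. Draw $\xi_k=(\xi_k^p,\xi_k^v,\xi_k^h)$ uniformly from $Q$, and set $Z_k=Y_{k-1}+\xi_k$.
2. Let $\bar v_k$, $\bar t_k$ and $x_k$ be the horizontal velocity, landing time and landing point of $Z_k$. Set $\bar u_k=(\bar v_k,\bar t_k)$.
3. Set $g_k=\nabla F(x_k)$, $n_k=(g_k,1)/\sqrt{1+\|g_k\|^2}$ and $a_k=\langle\bar u_k,n_k\rangle$.
4. Draw $b_k>0$ with density $(b/\tau)e^{-b^2/(2\tau)}$.
5. Set $u_k=(v_k,t_k)=\bar u_k-(a_k+b_k)n_k$ and $Y_k=\Psi(x_k,u_k)$.

Return the point among $x_1,\dots,x_N$ with the least value of $F$.

---

Step 5 replaces the incoming normal speed $a_k$ by an outgoing normal speed $b_k$. We write $Y_k=\mathsf B(Z_k,b_k)$ for the map defined by Steps 2, 3 and 5. The perturbation in Step 1 has a small upward bias, which keeps the arc admissible even at a kink of $F$.

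Round $k$ is *well defined* if $Z_k$ is admissible and $F$ is differentiable at $x_k$. In that case $a_k>0$, because $a_k$ is a positive multiple of $\phi_{Z_k}'(\bar t_k)$. Define the *impulse* $\lambda_k=(a_k+b_k)/\sqrt{1+\|g_k\|^2}$. Then
$$v_k=\bar v_k-\lambda_kg_k,\qquad t_k=\bar t_k-\lambda_k,\qquad\lambda_k\ge b_k/\sqrt2,\qquad\|u_k\|^2\le\|\bar u_k\|^2+b_k^2.\tag{4}$$

Let $\mathcal E_k$ be the event that every round $j\le k$ is well defined and satisfies
$$H(Z_j)\le F(0)+1/20\qquad\text{and}\qquad b_j\le1/10.$$
The event $\mathcal E_0$ always holds. Put $\theta_k=\bar t_k-t_{k-1}$ and $r_k=\xi_k^p+t_{k-1}\xi_k^v$.

**Lemma 3.** *On $\mathcal E_{k-1}$, we have $\|r_k\|\le3\sqrt d\rho$ and $\phi_{Z_k}(t_{k-1})\le-\rho$, and round $k$ is almost surely well defined. On $\mathcal E_k$,*
$$\|\bar u_k\|,\|u_k\|\le\tfrac32,\qquad0<\theta_k\le3,\qquad x_k=x_{k-1}+\theta_k\bar v_k+r_k,\qquad\|x_k\|\le5k.$$

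**Proof.** We use induction on $k$. On $\mathcal E_{k-1}$ we have $|t_{k-1}|\le3/2$, which gives the bound on $r_k$. By (2), the horizontal position of $Z_k$ at time $t_{k-1}$ is $x_{k-1}+r_k$, and
$$\phi_{Z_k}(t_{k-1})=F(x_{k-1}+r_k)-F(x_{k-1})-\xi_k^h\le3\sqrt d\rho-4d\rho\le-\rho.$$
Hence $Z_k$ is admissible, $\theta_k>0$, and $x_k=x_{k-1}+r_k+\theta_k\bar v_k$. Given the past, $Z_k$ has a density. By Lemma 12, $F$ is therefore almost surely differentiable at $x_k$.

Since $Z_k=\Psi(x_k,\bar u_k)$, on $\mathcal E_k$ we have
$$\|\bar u_k\|^2=2\big(H(Z_k)-F(x_k)\big)\le2.1-2\big(F(x_k)-F_*\big).\tag{5}$$
By (4), $\|u_k\|^2\le2.11<9/4$. It follows that $\theta_k\le3$ and $\|x_k-x_{k-1}\|\le9/2+3\sqrt d\rho\le5$. ∎

The density in Step 4 is chosen so that the next lemma holds.

**Lemma 4.** *Let $\mathcal A$ be the set of admissible arcs, and let $b$ be drawn as in Step 4. For every measurable $\psi\ge0$,*
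$$\int_{\mathcal A}\mathbb E_b\big[\psi(\mathsf B(z,b))\big]\,e^{-H(z)/\tau}\,dz\ \le\ \int_{\mathbb R^m}\psi(z)\,e^{-H(z)/\tau}\,dz.$$

**Proof.** At a point $x$ where $F$ is differentiable, put $s=\sqrt{1+\|\nabla F(x)\|^2}$ and $n=(\nabla F(x),1)/s$. Decompose $u=u_\perp+an$ with $u_\perp\perp n$. By Lemma 12, $\Psi$ is injective on each of the regions $\{a>0\}$ and $\{a<0\}$, its Jacobian has absolute value $s|a|$, and it maps the first region onto almost all of $\mathcal A$.

For $a>0$ we have $\mathsf B(\Psi(x,u),b)=\Psi(x,u_\perp-bn)$, which does not depend on $a$. Using (2) and $\int_0^\infty ae^{-a^2/(2\tau)}da=\tau$, the left-hand side equals
$$\int dx\int du_\perp\int_0^\infty\psi\big(\Psi(x,u_\perp-bn)\big)\exp\Big(-\frac{F(x)+\|u_\perp\|^2/2+b^2/2}{\tau}\Big)\,s\,b\,db.$$
By the change of variables on the second region, this is the integral of $\psi e^{-H/\tau}$ over the image of that region. ∎

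We now show that the energy stays bounded throughout the epoch.

**Lemma 5.** *Under Assumption 2, $\mathbb P[\mathcal E_N]\ge1-2NP^{-2}$.*

**Proof.** If an arc $z=(p,v,h)$ has $\|v\|\le3/2$, then for every $\xi\in Q$,
$$H(z+\xi)-H(z)\le(4d+1)\rho+\tfrac32\sqrt d\rho+d\rho^2/2\le7d\rho.\tag{6}$$
We claim that for $1\le k\le N$ and every measurable $\psi\ge0$,
$$\mathbb E[\psi(Z_k);\mathcal E_{k-1}]\le M_k\int\psi(z)\,e^{(F(0)-H(z))/\tau}dz,\qquad M_k=\rho^{-m}e^{7dk\rho/\tau}.\tag{7}$$
For $k=1$, the arc $Z_1$ has density $\rho^{-m}$ on $Y_0+Q$. On this cube $H\le F(0)+7d\rho$ by (6), so (7) holds.

Assume (7) for $k$. Define $\psi'(z)=\mathbb I_{\{\|v\|\le3/2\}}\,\mathbb E_\xi[\psi(z+\xi)]$, with $\xi$ uniform on $Q$. By Lemma 3, the induction hypothesis and Lemma 4,
$$\mathbb E[\psi(Z_{k+1});\mathcal E_k]=\mathbb E[\psi'(Y_k);\mathcal E_k]\le\mathbb E[\psi'(\mathsf B(Z_k,b_k));\mathcal E_{k-1}]\le M_k\int\psi'\,e^{(F(0)-H)/\tau}.$$
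By (6) and translation invariance of Lebesgue measure, the last integral is at most $e^{7d\rho/\tau}\int\psi\,e^{(F(0)-H)/\tau}$. This proves (7). By (3), $M_k\le e\rho^{-m}$.

On $\mathcal E_{k-1}$, Lemma 3 gives $\|x_{k-1}\|\le5(k-1)$ and $\|u_{k-1}\|\le3/2$. Also, $F(x_{k-1})-F(0)\in[-1,1/20]$. So every coordinate of $Z_k-Y_0$ is at most $5N$ in absolute value. Apply (7) to the indicator of the part of this cube where $H>F(0)+1/20$. Since $10N/\rho\le P^4/10$ and $m\le3d$,
$$\mathbb P\big[\mathcal E_{k-1},\ H(Z_k)>F(0)+\tfrac1{20}\big]\le e\,(10N/\rho)^m\,e^{-1/(20\tau)}\le P^{12d}P^{-20d}\le P^{-8}.$$
Moreover, $\mathbb P[b_k>1/10]=e^{-1/(200\tau)}\le P^{-2}$. A union bound over $k$ completes the proof. ∎

A bounded energy and a large total impulse together force progress.

**Lemma 6.** *Under Assumption 2, with probability at least $1-2NP^{-2}-P^{-1}$, the event $\mathcal E_N$ holds and $\min_{1\le k\le N}F(x_k)\le F_*+0.95$.*

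**Proof.** The $b_k$ are independent, and $\mathbb P[b_k\ge\sqrt\tau]=e^{-1/2}>0.6$. By Hoeffding's inequality, at least half of them are at least $\sqrt\tau$, except with probability $e^{-N/50}\le P^{-1}$. Suppose that this happens and that $\mathcal E_N$ holds. By (4) and $N\sqrt\tau\ge6D$,
$$\Lambda:=\sum_{k=1}^N\lambda_k\ge\frac{N\sqrt\tau}{2\sqrt2}>2D.\tag{8}$$

Assume for a contradiction that $F(x_k)>F_*+0.95$ for $k=1,\dots,N$. Then (5) and (4) give $\|\bar u_k\|^2\le0.2$ and $\|u_k\|^2\le0.21$, so both norms are at most $1/2$. Since $\theta_k=\lambda_k+t_k-t_{k-1}$, the total flight time satisfies
$$\Theta:=\sum_{k=1}^N\theta_k=\Lambda+t_N\le\Lambda+\tfrac12.\tag{9}$$

Consider the virial $V_k=\langle v_k,x_k-x_*\rangle$, which starts at $V_0=0$. Using (4), Lemma 3 and $\bar v_k=v_{k-1}+\xi_k^v$, we get
$$V_k-V_{k-1}=\theta_k\|\bar v_k\|^2-\lambda_k\langle g_k,x_k-x_*\rangle+\langle\xi_k^v,x_{k-1}-x_*\rangle+\langle\bar v_k,r_k\rangle.$$
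By convexity, $\langle g_k,x_k-x_*\rangle\ge F(x_k)-F_*>0.95$. By (3), the last two terms sum over $k$ to at most $N\sqrt d\rho\,(D+5N+2)\le10^{-5}$. Hence
$$V_N\le\Theta/4-0.95\Lambda+10^{-5}.$$
On the other hand, $\|x_N-x_*\|\le D+\Theta/2+3N\sqrt d\rho$ and $\|v_N\|\le1/2$, so
$$V_N\ge-D/2-\Theta/4-10^{-5}.$$
Combining these two bounds with (9) gives $0.45\Lambda\le D/2+0.26\le0.76D$. This contradicts (8). ∎

The same guarantee, with a slightly larger constant, holds with approximate oracles and finitely many bits. For $\sigma>0$, define the difference quotients
$$\partial_i^+F(x)=\frac{F(x+\sigma e_i)-F(x)}\sigma,\qquad\partial_i^-F(x)=\frac{F(x)-F(x-\sigma e_i)}\sigma.$$

**Definition 4.** An *$(\eta,\sigma)$-oracle* for $F$ answers a value query at $x$ with a number $\hat F(x)$ such that $|\hat F(x)-F(x)|\le\eta$. It answers a gradient query at $x$ with a vector $\hat g$ such that
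$$\partial_i^-F(x)-3\eta/\sigma\le\hat g_i\le\partial_i^+F(x)+3\eta/\sigma,\qquad i=1,\dots,d.$$
The errors may be chosen adaptively.

**Proposition 7.** *Let $F$ satisfy Assumption 2, and let $\eta=P^{-30}$ and $\sigma=P^{-17}$. Given an $(\eta,\sigma)$-oracle for $F$, Algorithm 3 of Section 5.2 returns a point $x$ with $F(x)\le F_*+0.96$ with probability at least $1-\delta$. It always uses $O(d\ell)$ bits, $O(N\ell)$ value queries and at most $N$ gradient queries. Its queries and its output lie in $\mathcal B(P^2)$.*

The proof is in Appendix B.

### 4.2 Algorithm for General Lipschitz Objectives

We now chain the epochs. A Gauge projection at the end of each epoch brings the point back to $\mathcal C$ with almost no loss.

---

**Algorithm 2** Linear-Memory Optimization on $\mathcal C$.

Let $J$ be the least integer with $0.97^J\le\epsilon$, and set $y_0=0$. For $j=0,\dots,J-1$:

1. Set $\Delta_j=0.97^j$, $\beta_j=\Delta_j/(5\kappa)$ and $D_j=2/\beta_j$. Let $q_j$ be the multiple of $\Delta_j$ nearest to $f(y_j)$.
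2. Run Algorithm 3 on $F_j(x)=\big(\tilde f(y_j+\beta_jx)-q_j\big)/\Delta_j$, with radius $D_j$ and failure probability $\delta/J$. Let $x$ be its output.
3. Round $y_j+\beta_jx$ to a grid point $w$ at distance at most $\Delta_j/(1000\kappa)$.
4. Let $y_{j+1}\in\mathcal C$ be the point given by Lemma 2 for $w$ and $\zeta=\Delta_j/1200$.

Return $y_J$.

---

**Theorem 8.** *Suppose that Assumption 1 holds, and let $\epsilon,\delta\in(0,1/2]$. Put*
$$L=\ln\frac{d\kappa}{\epsilon\delta},\qquad T=\frac{\kappa\sqrt{dL}}\epsilon+L^2.$$
*Algorithm 2 returns $y_J\in\mathcal C$ such that $f(y_J)\le f_*+\epsilon$ with probability at least $1-\delta$. It uses $O(dL)$ bits and $O(d)$ arithmetic operations per oracle call. It can be run with either*

*(a) $O(TL)$ first-order calls and $O(TL^2)$ separation calls, or*

*(b) $O(T(d+L))$ value calls and $O(T(d+L)L)$ membership calls.*

**Proof.** *Correctness.* We show that $f(y_j)-f_*\le\Delta_j$ as long as no epoch fails. This holds for $j=0$. If it holds for $j$, then by Lemma 1 the function $F_j$ satisfies Assumption 2 with $D=D_j$, because $\mathcal C$ has diameter at most 2. By Proposition 7, with conditional probability at least $1-\delta/J$,
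$$\tilde f(y_j+\beta_jx)\le f_*+0.96\Delta_j.$$
By Lemmas 1 and 2, Steps 3 and 4 each lose at most $0.005\Delta_j$. Therefore $f(y_{j+1})\le f_*+\Delta_{j+1}$. A union bound over the epochs gives the claim.

*The oracle for $F_j$.* Apply Lemma 2 at $y_j+\beta_jx$ with $\zeta=\eta\Delta_j/20$. This gives $F_j(x)$ to within $0.3\eta$, which leaves room to round the value to within $\eta/2$.

In case (a), the vector $\hat g=\tilde g/(5\kappa)$ satisfies $F_j(x')\ge F_j(x)+\langle\hat g,x'-x\rangle-\eta/2$ for all $x'$. Taking $x'=x\pm\sigma e_i$ gives the inequalities of Definition 4 with error $\eta/(2\sigma)$.

In case (b), let $\hat g_i=(\hat F_j(x+\sigma e_i)-\hat F_j(x))/\sigma$, at the cost of $d+1$ value queries. This is within $2\eta/\sigma$ of $\partial_i^+F_j(x)$, and $\partial_i^+F_j(x)\ge\partial_i^-F_j(x)$ by convexity.

In both cases Definition 4 still holds after a rounding error of $\eta$ per coordinate.

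*Complexity.* We have $J=O(L)$ and $\sum_jD_j=O(\kappa/\epsilon)$, and $\ell=O(L)$ in every epoch. The total number of rounds is therefore $O(T)$. Each round makes $O(L)$ value queries and one gradient query to $F_j$. Each use of Lemma 2 takes $O(1)$ calls to the oracle for $f$ and $O(L)$ calls to the oracle for $\mathcal C$. This gives (a) and (b).

The point $y_j$ is stored as a grid point $w$ together with the bisection endpoint that scales it (see Section 5.1). All other data are counters and a constant number of vectors and scalars, with $O(L)$ bits per entry. ∎

**Optimality of the bound.** On the unit ball with $\epsilon=\Theta(d^{-1/2})$, every randomized algorithm needs $\Omega(d)$ first-order calls, whatever its memory [NY83, GKNS21]. Hence the exponent $1/2$ cannot be lowered in any bound of the form $\widetilde O(d^{\alpha}/\epsilon)$. We do not prove that the dependence on $\epsilon$ is optimal.

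### 4.3 Algorithm for Strongly Convex Objectives

Under quadratic growth, and in particular under strong convexity, the epochs can be shorter.

**Theorem 9.** *In the setting of Theorem 8, suppose that $f(y)-f_*\ge\frac\mu2\|y-y_*\|^2$ on $\mathcal C$, for a minimizer $y_*$ and a known $\mu>0$. Run Algorithm 2 with*
$$D_j=\max\big\{1,\ \min\{2,\sqrt{2\Delta_j/\mu}\}/\beta_j\big\}.$$
*Then the conclusions of Theorem 8 hold with $T=\widetilde O\big(\sqrt d\,(1+\kappa/\sqrt{\mu\epsilon})\big)$.*

**Proof.** If $f(y_j)-f_*\le\Delta_j$, then $\|y_j-y_*\|\le\min\{2,\sqrt{2\Delta_j/\mu}\}$. So $F_j$ satisfies Assumption 2 with the new radius. The rest of the proof is unchanged, with $\sum_jD_j=O(J+\kappa/\sqrt{\mu\epsilon})$. ∎

## 5 Implementation using Approximate Oracles and Finite Precision

### 5.1 Approximating $\tilde f$ and its Subgradients

**Proof of Lemma 2.** If $w\in\mathcal C$, take $y=w$, $\hat f=f(w)$ and $\tilde g=g_w$. The claims follow from $\tilde f\ge A_w$, with $A_w$ as in (1).

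Otherwise, bisect the interval $[1,\lceil\kappa\|w\|\rceil]$ to find $\gamma_-<\gamma_+\le\gamma_-+\zeta$ with $w/\gamma_-\notin\mathcal C$ and $w/\gamma_+\in\mathcal C$. Set
$$y=w/\gamma_+,\qquad\hat f=\gamma_+f(y)+3(\gamma_+-1).$$
Then $\hat f-f(y)=(\gamma_+-1)(f(y)+3)\ge0$. Let $\gamma=\gamma_{\mathcal C}(w)\in[\gamma_-,\gamma_+]$ and $x=w/\gamma$. Since $\gamma\|x-y\|=(\gamma_+-\gamma)\|y\|\le\zeta$,
$$|\hat f-\tilde f(w)|\le(\gamma_+-\gamma)(|f(y)|+3)+\gamma|f(y)-f(x)|\le6\zeta.$$

Let $a$ be the separating vector returned at $w/\gamma_-$. As $0$ is interior to $\mathcal C$, we have $\langle a,w\rangle>0$. The vector $\nu=\gamma_-a/\langle a,w\rangle$ satisfies $\langle\nu,w\rangle=\gamma_-$, and $\langle\nu,\cdot\rangle\le1$ on $\mathcal C$. Hence $\|\nu\|\le\kappa$, and $\langle\nu,w'\rangle-1\le S_{\mathcal C}(w')$ for all $w'$. By (1), the affine function
$$w'\mapsto\langle g_y,w'\rangle+c_y+(3+c_y)(\langle\nu,w'\rangle-1)$$
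lies below $\tilde f$. Its value at $w$ is $\hat f-(3+c_y)(\gamma_+-\gamma_-)\ge\tilde f(w)-10\zeta$. So its slope $\tilde g=g_y+(3+c_y)\nu$ has the required property. ∎

Between oracle calls, this procedure keeps the two endpoints and rounded copies of $g_y$ and $c_y$. Since $\|\nu\|\le\kappa$, keeping $O(L)$ bits per entry is enough for the rounding allowance in the proof of Theorem 8.

### 5.2 Approximating the Bounces

Let $[\cdot]$ round each coordinate down to a multiple of $\eta$.

---

**Algorithm 3** Bouncing on the Graph of $F$ (Finite-Precision Version).

Set $\hat Y_0=(0,0,[\hat F(0)])$ and $\hat t_0=0$. For $k=1,\dots,N$:

1. Draw $\hat\xi_k$ uniformly from $Q$, and store $(\hat p,\hat v,\hat h)=[\hat Y_{k-1}+\hat\xi_k]$.
2. Perform $\lceil\log_2(4/\eta)\rceil$ bisection steps on the interval from $\hat t_{k-1}$ to $2$. The midpoint $t$ replaces the left endpoint if $\hat F(\hat p+t\hat v)+t^2/2<\hat h$, and replaces the right endpoint otherwise. Let $\tilde t$ be the final left endpoint.
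3. Set $\hat x_k=[\hat p+\tilde t\hat v]$. Query the value at $\hat x_k$ and store $[\hat F(\hat x_k)]$. Query the gradient $\hat g$ at $\hat x_k$.
4. Evaluate Steps 3–5 of Algorithm 1 with $\hat x_k$, $(\hat v,\tilde t)$, $\hat g$ and $[\hat F(\hat x_k)]$ in place of $x_k$, $\bar u_k$, $g_k$ and $F(x_k)$. Round the resulting $Y_k$ and $t_k$, and store them as $\hat Y_k$ and $\hat t_k$.

Return the point $\hat x_k$ with the least rounded value. If at any time $|\hat t_k|\ge2$, or a real number to be stored exceeds $P$ in absolute value, stop and return $0$.

---

The algorithm keeps only the data of the current round and the best point found so far. The resource bounds in Proposition 7 follow directly.

Rounding errors could grow quickly along a billiard trajectory, so we do not track them across rounds. Instead, the error of one round is much smaller than the side of $Q$, and the next perturbation absorbs it with high probability. Appendix B makes this precise with a coupling.

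## 6 Applying the Algorithm to Standard Oracle Problems

### 6.1 The Unit Ball

On the unit ball we have $\kappa=1$, and separation needs no oracle. If $\epsilon\le d^{-1/2}$ and $\delta=1/3$, then $L=O(\ln(1/\epsilon))$. Theorem 8(a) then gives the result announced in the introduction.

**Corollary 10.** *Let $\epsilon\le\min\{1/2,d^{-1/2}\}$, and let $f$ be convex and 1-Lipschitz on $\mathcal B(1)$ with $|f(0)|\le1$. An $\epsilon$-suboptimal point can be found with probability at least $2/3$, using $O(d\ln(1/\epsilon))$ bits and*
$$O\Big(\frac{\sqrt d}{\epsilon}\,\ln^{3/2}\frac1\epsilon\Big)$$
*first-order calls.*

### 6.2 Optimization versus Feasibility

In the feasibility problem, a convex subset of $\mathcal B(1)$ contains an unknown ball of radius $\epsilon$, and one must find a point of the set using a Separation Oracle. Blanchard [Bla24] proved the following for $\epsilon\ge e^{-d^{o(1)}}$ and $\alpha\in[0,1/4]$: a randomized algorithm either uses $d^{1+\alpha}$ bits or makes $d^{-2\alpha}\epsilon^{-2(1-4\alpha)+o(1)}$ calls.

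Take $\alpha=1/100$ and $\epsilon=d^{-k}$ for a large fixed $k$, and let $d$ grow. With $O(d\ln d)$ bits, feasibility then needs more than $\epsilon^{-1.9}$ calls, while Corollary 10 solves optimization with fewer than $\epsilon^{-1.1}$. The same gap appears for two problems even closer to feasibility.

**Corollary 11.** *With $\widetilde O(d)$ bits and probability at least $2/3$, one can do the following.*

*(i) Given $\|c\|\le1$ and a set $\mathcal C$ as in Assumption 1, minimize $\langle c,\cdot\rangle$ over $\mathcal C$ to accuracy $\epsilon$ with $\widetilde O(\kappa\sqrt d/\epsilon)$ separation calls.*

*(ii) Given a system of inequalities $\langle a_i,x\rangle\le b_i$ with $\|a_i\|=1$, whose solutions in $\mathcal B(1)$ contain a ball of radius $\epsilon$, find a solution with $\widetilde O(\sqrt d/\epsilon)$ calls to an oracle that returns a pair $(a_i,b_i)$ maximizing $\langle a_i,x\rangle-b_i$.*

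**Proof.** Part (i) is Theorem 8(a) for a linear objective. For (ii), the oracle is a First-Order Oracle for $f(x)=\max_i(\langle a_i,x\rangle-b_i)$, whose minimum on $\mathcal B(1)$ is at most $-\epsilon$. If $f(0)\le0$, return $0$. Otherwise $0<f(0)\le1$, and Theorem 8(a) returns a point where $f\le0$. ∎

Part (i) uses the same kind of oracle as the lower bound. The difference is the known interior ball, which makes the Gauge function available.

## 7 Discussion

We used the Gauge function to merge an objective and a constraint into one convex potential, and we minimized this potential by a momentum method with random rebounds. The number of oracle calls is, up to logarithms, the geometric mean of those of gradient descent and cutting plane methods. The memory is that of gradient descent.

**Limitations.** The algorithm is randomized, and it needs function values to inverse-polynomial accuracy. Lemma 4 uses the same potential in every round, so the analysis does not cover stochastic or online losses.

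**Future directions.** We have determined, up to logarithms, when gradient descent is Pareto-optimal. We have not determined the whole trade-off curve asked for in [WS19]. In particular, we do not know whether $\mathrm{poly}(d)/\epsilon^{1-c}$ calls, or even $\mathrm{poly}(d,\ln(1/\epsilon))$ calls, suffice with nearly linear memory. We also do not know whether a deterministic algorithm can match Theorem 8.

## Appendix A: Technical Lemmas

Throughout the appendices, $F$ satisfies Assumption 2. Let $\mathcal D$ be the set of points where $F$ is differentiable. It is a Borel set whose complement has measure zero.

We use the following form of the area formula [EG15, Chapter 3]. A locally Lipschitz map $\Psi\colon\mathbb R^m\to\mathbb R^m$ sends null sets to null sets. If it is injective on a Borel set $\Gamma$, then $\int_{\Psi(\Gamma)}\psi=\int_\Gamma(\psi\circ\Psi)\,|\det\nabla\Psi|$ for every measurable $\psi\ge0$.

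**Lemma 12.** *For $x\in\mathcal D$, let $\chi(x,v,t)=t+\langle\nabla F(x),v\rangle$, and let $\Gamma_\pm=\{(x,v,t):x\in\mathcal D,\ \pm\chi>0\}$. The map $\Psi$ of (2) is injective on each of $\Gamma_+$ and $\Gamma_-$, and $|\det\nabla\Psi|=|\chi|$ there. The image $\Psi(\Gamma_+)$ is the set of admissible arcs whose landing point is in $\mathcal D$. It contains almost every admissible arc.*

**Proof.** The map $\Psi$ is locally Lipschitz and leaves $v$ unchanged. For $x\in\mathcal D$, its Jacobian determinant is therefore, up to sign,
$$\det\begin{pmatrix}I&-v\\ \nabla F(x)^\top&t\end{pmatrix}=\chi(x,v,t).$$

If $z=\Psi(x,v,t)$ with $x\in\mathcal D$, then $\phi_z(t)=0$ and $\phi_z'(t)=\chi$. On $\Gamma_+$ the arc $z$ is thus admissible, and $t$ is the larger root of $\phi_z$. On $\Gamma_-$, it is the smaller root. In either case $z$ determines $(x,v,t)$.

Conversely, an admissible arc with landing time $t$ and landing point $x$ equals $\Psi(x,v,t)$. If $x\in\mathcal D$, then $\phi_z'(t)>0$ by convexity, so the arc lies in $\Psi(\Gamma_+)$. The remaining admissible arcs lie in $\Psi(\mathcal D^c\times\mathbb R^{d+1})$, which is a null set. ∎

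The next lemma adapts an argument of [LSV18] to landing points. Define
$$\omega_i(x)=\partial_i^+F(x)-\partial_i^-F(x)\ge0,\qquad\omega(x)=\sum_{i=1}^d\omega_i(x).$$

**Lemma 13.** *In Algorithm 1, $\mathbb E[\omega(x_k);\mathcal E_k]\le18d\sigma/\rho^2$ for $k=1,\dots,N$.*

**Proof.** We have $\partial_i^+F(x)=\partial_i^-F(x+\sigma e_i)$ and $|\partial_i^-F|\le1$. The integral of $\omega_i$ over any segment parallel to $e_i$ therefore telescopes to at most $2\sigma$. It follows that the integral of $\omega$ over any axis-parallel cube of side $\rho$ in $\mathbb R^d$ is at most $2d\sigma\rho^{d-1}$.

Condition on the first $k-1$ rounds, on the event $\mathcal E_{k-1}$. Then $Z_k$ is uniform on a cube $Q_p\times Q_v\times Q_h$ of side $\rho$. On $\mathcal E_k$ we have $\|\bar u_k\|\le3/2$, so $|\bar t_k|\le3/2$ and $\chi(x_k,\bar u_k)\le3$. We change variables by Lemma 12 and drop the constraint on $h$. The conditional expectation is then at most
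$$3\rho^{-m}\int_{Q_v}dv\int_{-3/2}^{3/2}dt\int_{Q_p+tv}\omega(x)\,dx\le3\rho^{-m}\cdot\rho^d\cdot3\cdot2d\sigma\rho^{d-1}=\frac{18d\sigma}{\rho^2}.\qquad∎$$

## Appendix B: Proof of Proposition 7

We couple Algorithms 1 and 3. Say that the two runs *agree after round $k$* if
$$\|\hat Y_k-Y_k\|\le P^{-7}\qquad\text{and}\qquad|\hat t_k-t_k|\le P^{-7}.$$
They agree after round $0$.

**The coupling.** Both runs use the same $b_k$. Suppose that they agree after round $k-1$. The uniform distributions on $Y_{k-1}+Q$ and $\hat Y_{k-1}+Q$ are then at total variation distance at most $\sqrt m\,P^{-7}/\rho\le P^{-3}$. We draw $(\xi_k,\hat\xi_k)$ from a maximal coupling, so that
$$\hat Y_{k-1}+\hat\xi_k=Z_k\tag{10}$$
with conditional probability at least $1-P^{-3}$. If the runs do not agree, we draw the perturbations independently. Given the joint past, each perturbation is uniform on $Q$, so each run has its correct law.

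By Lemma 13, Markov's inequality and (3),
$$\mathbb P[\mathcal E_k,\ \omega(x_k)>P^{-8}]\le18d\,P^{8-17+6}\le P^{-2}.$$
Consider the event on which the following three statements hold:

- the conclusion of Lemma 6;
- $\omega(x_k)\le P^{-8}$ for every $k$;
- equation (10) holds in every round that starts in agreement.

Its probability is at least $1-3NP^{-2}-NP^{-3}-P^{-1}\ge1-\delta$. We show by induction that on this event the runs agree after every round. Assume agreement after round $k-1$, and write $\phi=\phi_{Z_k}$.

**The landing time.** By Lemma 3, $\phi$ is 4-Lipschitz on $[-2,2]$ and $\phi(t_{k-1})\le-\rho$. Hence $\phi(\hat t_{k-1})\le-\rho/2$, and $\hat t_{k-1}<\bar t_k\le3/2$. Since $\phi$ is convex and vanishes at $\bar t_k$, for $t\in[\hat t_{k-1},2]$ it has the sign of $t-\bar t_k$ and satisfies
$$|\phi(t)|\ge\frac\rho8\,|t-\bar t_k|.$$
By (10), the stored arc is $[Z_k]$. So for $|t|\le2$,
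$$\big|\hat F(\hat p+t\hat v)+t^2/2-\hat h-\phi(t)\big|\le(2+3\sqrt d)\eta\le5d\eta.$$
A bisection test is therefore correct whenever $|t-\bar t_k|>40d\eta/\rho$. The left endpoint never exceeds $\bar t_k+40d\eta/\rho$, the right endpoint never falls below $\bar t_k-40d\eta/\rho$, and the final interval has length at most $\eta$. Consequently,
$$|\tilde t-\bar t_k|\le P^4\eta,\qquad\|\hat x_k-x_k\|\le2P^4\eta,\qquad\big|[\hat F(\hat x_k)]-F(x_k)\big|\le3P^4\eta.\tag{11}$$

**The gradient.** By convexity, the $i$th coordinate of $g_k$ lies between $\partial_i^-F(x_k)$ and $\partial_i^+F(x_k)$. The functions $\partial_i^\pm F$ are $(2/\sigma)$-Lipschitz. Definition 4 and (11) then give
$$\|\hat g-g_k\|\le\omega(x_k)+d\,\frac{3\eta+4P^4\eta}{\sigma}\le P^{-8}+\frac{P^5\eta}\sigma=2P^{-8}.$$

**The update.** From the inputs $(x,v,t,g,F(x))$ and the draw $b$, Steps 3–5 of Algorithm 1 compute
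$$\lambda=\frac{t+\langle g,v\rangle}{1+\|g\|^2}+\frac b{\sqrt{1+\|g\|^2}},\qquad v'=v-\lambda g,\qquad t'=t-\lambda,$$
and the arc $\big(x-t'v',\ v',\ F(x)+(t')^2/2\big)$. Regard $F(x)$ as a separate input. On the region $\|(v,t)\|\le2$, $\|g\|\le2$, $0\le b\le1$, these outputs are Lipschitz in the inputs, with an absolute constant.

We have shown that each input differs between the two runs by at most $2P^{-8}$. The outputs thus differ by $O(P^{-8})$, including the final rounding. This is at most $P^{-7}$ when $C_0$ is large enough, so the runs agree after round $k$. By Lemma 3 and (3), the stopping rule of Algorithm 3 is not triggered.

**The output.** By Lemma 6, some round $k$ has $F(x_k)\le F_*+0.95$. The rounded values compared by Algorithm 3 have error at most $2\eta$. By (11), its output $x$ satisfies
$$F(x)\le F(\hat x_k)+4\eta\le F_*+0.95+2P^4\eta+4\eta\le F_*+0.96.\qquad∎$$
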